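\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\wM}{\widetilde M}
\newcommand{\cO}{\mathcal O}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Cyl}{Cyl}

\begin{document}

\title[Broken lines and exponential growth]{Broken lines and Novikov's exponential growth conjecture in dimension three}
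\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Novikov's exponential growth conjecture on closed three-manifolds, for every closed Morse $1$-form and every Riemannian metric whose gradient is transverse. We show further that the incidence series and the zeta function extend meromorphically to a half-plane, which in the circle-valued case corresponds to the unit disc. For incidence series this domain is optimal. The proof uses passage time, which corresponds to the Lurie--Tanaka translation distance on broken lines, to bound the twisting of trajectories near a saddle. This leads to a finite linear equation for the Novikov differential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the size of the following integers:

\begin{definition}\label{def.main}
Let $M$ be a closed connected smooth manifold and let $\omega$ be a closed $1$-form with nondegenerate zeros. A {\it transverse gradient} is a vector field $v=-\grad\omega$, formed with any smooth Riemannian metric, whose stable and unstable manifolds meet transversally.

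Let $\wM$ be the universal cover and $G$ its deck group. Choose $F:\wM\to\RR$ with $dF=\omega$, and define $\xi:G\to\RR$ by $F(gx)=F(x)+\xi(g)$. Orient the unstable manifolds in $\wM$ invariantly under $G$. If $p$ and $q$ are critical points of $F$ of indices $i$ and $i-1$, their {\it incidence number} $n(p,q)$ is the signed count of trajectories from $p$ to $q$.
\end{definition}

\begin{example}\label{ex.circle}
Suppose that $\omega=df$ for a Morse function $f:M\to\RR/\ZZ$. The differential of the Novikov complex over $\ZZ((t))$ has as its entries the {\it incidence series}
$$\sum_k n_kt^k,\qquad n_k=\sum_{\xi(g)=-k}n(p,gq).$$
\end{example}

Novikov conjectured that the numbers $n_k$ grow at most exponentially, so that these formal series converge near the origin. The conjecture has been stated for all transverse gradients, for generic ones, and for analytic forms \cite{novikov}; its history is described in \cite{paj3}. Burghelea and Haller state it for arbitrary closed Morse forms in \cite[\S8.2, Conjecture 1(a)]{bh2}. Our first result proves all of these statements in dimension three, even when no cancellation between different homotopy classes is allowed:

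\begin{theorem}\label{thm.A}
Let $v$ be a transverse gradient on a closed three-manifold. There is a constant $C$ such that, for every critical point $p$ and every $R\geq0$,
$$\sum_{F(q)\geq F(p)-R}|n(p,q)|\leq Ce^{CR}.$$
\end{theorem}

Once the series converge, one can ask how far they continue. Throughout, $\rho$ denotes a finite-dimensional unitary representation of $G$.

\begin{theorem}\label{thm.B}
Let $v$ be a transverse gradient on a closed three-manifold.
\begin{itemize}
\item[$(1)$] For all $p$, $q$ and $\rho$, the series $\sum_g n(p,gq)\rho(g)e^{s\xi(g)}$ converges absolutely for large $\re s$ and extends meromorphically to $\re s>0$.
\item[$(2)$] In the situation of Example \ref{ex.circle}, each incidence series extends meromorphically to $|t|<1$. Either it is rational, or the unit circle is its natural boundary. The second alternative occurs.
\end{itemize}
\end{theorem}

There is a companion conjecture for closed orbits \cite[\S8.2, Conjecture 1(b)]{bh2}. Suppose that the closed orbits of $v$, including multiple covers, are nondegenerate. For a conjugacy class $\gamma$ of $G$, set
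$$\nu(\gamma)=\sum_o\frac{\epsilon(o)}{m(o)}.$$
Here $o$ ranges over the closed orbits in the class $\gamma$, the sign $\epsilon(o)$ is the fixed point index of the return map, and $m(o)$ is the multiplicity. Our last result proves this conjecture in dimension three:

\begin{theorem}\label{thm.C}
Let $v$ be a transverse gradient on a closed three-manifold, with nondegenerate closed orbits. There is a constant $C$ such that $\sum_{\xi(\gamma)\geq-R}|\nu(\gamma)|\leq Ce^{CR}$ for all $R\geq0$. For every $\rho$, the function
$$\zeta_\rho(s)=\exp\sum_\gamma\nu(\gamma)\tr\rho(\gamma)\,e^{s\xi(\gamma)}$$
extends meromorphically to $\re s>0$.
\end{theorem}

\begin{remark}[Earlier Work]
The closest results hold in every dimension, but only for special gradients. Pajitnov proved rationality of the incidence series for a set of gradients which is $C^0$-open and dense among the transverse ones \cite{paj1,paj2}. Burghelea and Haller deduced convergence from a hypothesis on the volume growth of unstable manifolds, which they verified for a $C^0$-dense set of vector fields \cite{bh1}. Our theorems require no perturbation of $v$, no growth hypothesis, and no normal form at the zeros. Theorem \ref{thm.B} also shows that Pajitnov's rationality does not extend to all transverse gradients. Dimension three is the case in which Hutchings and Lee relate these series to Seiberg--Witten invariants \cite{hl}.
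\end{remark}

\begin{remark}[The Method]
The difficulty is that a trajectory can linger near a saddle for an arbitrarily long time at bounded cost in $F$. The return map to a cross section therefore has unbounded derivative. Lurie and Tanaka \cite{lt} organize such degenerations into a moduli stack of broken lines, with charts given by the translation distance between sections. We show that, with passage time as a coordinate, the passage by a saddle differs from the polar coordinate map by a bounded twist. We then push paths along the flow, straightening them at each return. Each straightening costs a bounded combination of finitely many unknown series, and the resulting linear system can be solved. We follow \cite{lt} in viewing passage time as a translation distance.

Three other ideas should be credited. Passage time was used as a variable near a saddle by Shilnikov \cite{shilnikov}. The angle function for a pair of orbits is taken from Gambaudo and Ghys \cite{gg}. Our linear system is modeled on the kneading theory of Milnor and Thurston \cite{mt}; see \cite{baillif} for a different extension of that theory to higher dimensions.
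\end{remark}

\begin{warning}
We assert nothing in dimensions greater than three. We also give no bound on the {\em unsigned} number of trajectories, which is the subject of Arnold's variant of the conjecture \cite{arnold}.
\end{warning}

\begin{notation}
The Novikov ring $\Lambda$ consists of the formal sums $\sum a_gg$, with $a_g\in\ZZ$, having finitely many terms in each region $\xi\geq-R$. We write $N_i$ for the free $\Lambda$-module of formal sums of critical points of index $i$ having finitely many terms in each region $F\geq-R$. The differential is $\partial p=\sum_qn(p,q)q$.

If $\beta$ is a path in $\CC$ which misses $y$, we write $w(\beta,y)$ for the change of $\arg(\beta-y)$ along $\beta$, divided by $2\pi$. The value of a constant $C$ may change from line to line.
\end{notation}

\section{Broken Lines Near a Saddle}

The purpose of this section is to prove a uniform estimate for the passage of trajectories by a saddle (Theorem \ref{thm.twist}). From now on, $\dim M=3$ and $v$ is a transverse gradient. If $\xi=0$, then all the series above are finite and there are no closed orbits. We therefore assume that $\xi\neq0$. Until \S\ref{sec.orbits}, we also assume that $\omega$ has $m\geq1$ zeros.

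\subsection{Cross Sections}

\begin{lemma}\label{lem.h}
There exist a smooth function $h:\wM\to\RR$, a homomorphism $\chi:G\to\ZZ$ with image $m\ZZ$, and a constant $c>0$ such that:
\begin{itemize}
\item[$(a)$] We have $h(gx)=h(x)+\chi(g)$ and $\ker\xi\subseteq\ker\chi$.
\item[$(b)$] We have $dh(v)>0$ away from the critical points of $F$, and the function $E=F+ch$ is nonincreasing along trajectories.
\item[$(c)$] The function $h$ is Morse and takes its critical points to $\ZZ+\frac12$. The critical points with a given value form one orbit of $\ker\chi$.
\end{itemize}
\end{lemma}

\begin{proof}
Represent a basis of $\operatorname{Hom}(G/\ker\xi,\RR)$ by closed forms which vanish near the zeros of $\omega$. Adding a small combination of these to $\omega$, we obtain a form $\omega'$ with rational periods, not all zero, such that $\omega'(v)\leq\frac12\omega(v)$. A positive multiple of $\omega'$ is the differential of a Morse map $M\to\RR/\ZZ$ which is surjective on fundamental groups. We separate its critical values by adding a small function which is locally constant near the zeros. Now compose with an orientation-reversing diffeomorphism $\RR/\ZZ\to\RR/m\ZZ$ which carries the critical values to the half-integers, and lift to $\wM$. Then $c\,dh(v)\leq-dF(v)$ for small $c>0$.
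\end{proof}

\begin{notation}
We call $h(x)$ the {\it level} of $x$. Put $V_j=h^{-1}(j)$ for $j\in\ZZ$, and let $V$ be the union of the $V_j$. The quotient $\Sigma=V/G$ is a closed surface, possibly disconnected.
\end{notation}

\begin{remark}\label{rem.compact}
Each $h^{-1}[i,j]/\ker\chi$ is a compact cobordism. The usual compactness theorem of Morse theory therefore applies: a sequence of trajectories in this cobordism has a subsequence converging to a broken trajectory. In particular, pieces of trajectories on which $h$ varies by a bounded amount have bounded diameter in $\wM$. By transversality, the indices of the critical points on a broken trajectory strictly decrease.
\end{remark}

\subsection{The Translation Distance Coordinate}

In the terminology of \cite{lt}, a {\it broken line} is a closed interval with a directed action of $\RR$ having finitely many fixed points. The {\it translation distance} from a non-fixed point $x$ to a point $y$ is the time needed to flow from $x$ to $y$; it is $\pm\infty$ when $y$ is not on the orbit of $x$. Consider a family of broken lines with two ordered sections which together meet every nonconstant orbit. By \cite[\S3.1]{lt}, it is classified by the translation distance $T\in(-\infty,\infty]$ between the sections. Thus $e^{-T}$ is a coordinate on the moduli stack, vanishing where the line breaks. We now arrange for it to be a smooth coordinate on our cross section.

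\begin{construction}[Boxes]\label{con.box}
Let $p$ have index $2$ and level $j+\frac12$. Since $v$ is a gradient, its linearization at $p$ is diagonalizable over $\RR$. Choose coordinates $(r,y)\in\RR\times\CC$ in which the linearization is diagonal, the local stable manifold is $\{y=0\}$, and the local unstable manifold is $\{r=0\}$. The $r$-component of $v$ is then $-r$ times a positive function. Multiplying $v$ by a positive function on $M$ changes none of our counts, so we may assume that the flow is
$$\dot r=-r,\qquad\dot y=Y(r,y),\qquad Y(r,0)=0.$$
Write $A=D_yY(0,0)=\operatorname{diag}(\mu_1,\mu_2)$ and $\mu=\frac12\min(\mu_1,\mu_2)>0$. After dilating the coordinates, we have
\begin{equation}\label{eq.box}
\|D_yY(r,y)-A\|\leq\tfrac\mu2(|r|+|y|),\qquad\text{and hence}\qquad\tfrac d{dt}|y|\geq\mu|y|,
\end{equation}
on the {\it box} $\{|r|\leq1,\ |y|\leq1\}$. Trajectories enter the box through the discs $D_\pm=\{r=\pm1\}$ and leave through the cylinder $\Cyl=\{y=e^{i\theta}\}$.

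A trajectory which leaves the box, in either direction of time, goes on to leave a fixed neighborhood of $p$. On the way, $h$ changes by an amount bounded below independently of the size of the box. We take the boxes small and $G$-equivariant, so that each trajectory meets the union of the boxes of one level in at most one interval. The flow then embeds $D_+\amalg D_-$ in $V_j$ and $\Cyl$ in $V_{j+1}$, and each of these embeddings remains injective in $\Sigma$. We identify these sets with their images.

A possibly broken trajectory which crosses the box from $D_+$ has two distinguished points, its entry and its exit. If $T\in[0,\infty]$ is the translation distance between them, the exit point has $r=e^{-T}$. These trajectories are therefore parametrized by $(\theta,r)\in S^1\times[0,1]$, and the entry point defines a map
$$\Psi:S^1\times[0,1]\to D_+.$$
It sends the circle $r=0$ to the center of $D_+$, and restricts to a diffeomorphism of the complements. It is continuous, since $|\Psi(\theta,r)|\leq r^\mu$. We use the same letter for the analogous map from the other half of $\Cyl$ to $D_-$.

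For a critical point of index $1$, we apply this construction to $-v$. In that case the cylinder lies in $V_j$, the discs lie in $V_{j+1}$, and $\Psi$ follows the flow forward.
\end{construction}

A {\it segment} in $S^1\times[0,1]$ will mean a path which is affine in the coordinates $(\theta,r)$ and along which $\theta$ varies by at most $2\pi$.

\begin{theorem}[Bounded Twisting]\label{thm.twist}
There is a constant $C$ such that $|w(\Psi\alpha,y)|\leq C$ for every segment $\alpha$ and every point $y\in\CC$ not on $\Psi\alpha$.
\end{theorem}

\subsection{The Proof of Theorem \ref{thm.twist}}

We compare two trajectories at equal translation distance from their entry points. Let $\Pi(\theta,r)=re^{i\theta}$. For $a=(\theta_a,e^{-T_a})$ with $T_a<\infty$, define $y_a:[0,\infty)\to\CC$ as follows. For $t\leq T_a$, it is the $y$-coordinate of the trajectory which starts at $\Psi(a)$. For $t\geq T_a$, it is $e^t\Pi(a)$. This is continuous in $(a,t)$.

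If $a\neq b$, then $y_a(t)\neq y_b(t)$ for all $t$. Before the first exit time this follows from uniqueness of solutions. Between the two exit times the absolute values differ, and afterwards we use the injectivity of $\Pi$. The argument of $y_a-y_b$ is constant once both trajectories have exited. Its total change $\Theta(a,b)$ over $[0,\infty)$ is therefore a continuous function of the pair $a\neq b$.

\begin{lemma}\label{lem.angle}
The function $\Theta$ is bounded.
\end{lemma}

\begin{proof}
By symmetry, assume that $T_a\leq T_b$. On $[0,T_a]$, both $|y_a|$ and $|y_b|$ are at most $e^{-\mu(T_a-t)}$. By \eqref{eq.box}, the difference $\delta=y_a-y_b$ satisfies
$$\dot\delta=(A+Q(t))\delta,\qquad\|Q(t)\|\leq\tfrac\mu2\bigl(e^{-t}+e^{-\mu(T_a-t)}\bigr).$$
Thus $\int_0^{T_a}\|Q\|\leq(\mu+1)/2$, whatever the value of $T_a$. The angle $\vartheta=\arg\delta$ satisfies
$$|\dot\vartheta-(\mu_2-\mu_1)\sin\vartheta\cos\vartheta|\leq\|Q\|.$$
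The trigonometric term is nonpositive on every second quadrant. To cross such a quadrant in the positive direction requires a contribution of at least $\pi/2$ to $\int\|Q\|$. The remaining quadrants obstruct motion in the negative direction in the same way. It follows that $|\vartheta(T_a)-\vartheta(0)|\leq\mu+1+2\pi$.

For $t\geq T_a$, the argument of $y_a$ is constant and $|y_b|\leq|y_a|$. The number $1-y_b/y_a$ then has positive real part, so the further change in $\arg\delta$ is less than $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.twist}]
Suppose first that $\alpha$ lies in $\{r>0\}$ and that $y=\Psi(b)\neq0$. The paths $\tau\mapsto y_{\alpha(\tau)}(t)-y_b(t)$ form a homotopy in $\CC\setminus\{0\}$, which gives
$$2\pi\,w(\Psi\alpha,\Psi b)=2\pi\,w(\Pi\alpha,\Pi b)+\Theta(\alpha(0),b)-\Theta(\alpha(1),b).$$
Since $r$ is monotone along $\alpha$, we can cut $\alpha$ into at most two pieces, on which $|\Pi\alpha|\geq|\Pi b|$ and $|\Pi\alpha|\leq|\Pi b|$ respectively. On the first, $\arg(\Pi\alpha-\Pi b)$ stays within $\pi/2$ of $\theta$. On the second, it stays within $\pi/2$ of a constant. Hence $|w(\Pi\alpha,\Pi b)|\leq2$, and Lemma \ref{lem.angle} gives the bound.

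The cases where $y=0$, or where one endpoint of $\alpha$ has $r=0$, follow by passing to a limit. If $|y|>1$, or if $\alpha$ lies in $\{r=0\}$, then $|w(\Psi\alpha,y)|\leq\frac12$.
\end{proof}

\section{The Intersection Cocycle}

In this section, we express the differential $N_2\to N_1$ through a cocycle on paths, and we compute its residues.

\subsection{Definitions}

Let $Z\subseteq\wM$ be the union of the stable manifolds of the critical points of indices $2$ and $3$, and put $P=Z\cap V$. The set $P$ is countable, though it may be dense. The trajectory of each $x\in P$ converges to a critical point $p(x)$ of index $2$.

Let $q$ have index $1$. Then $W^s(q)$ is an embedded surface, co-oriented by the orientation of $W^u(q)$. Put $Z_q=\overline{W^s(q)}\setminus W^s(q)$. By Remark \ref{rem.compact}, this is a closed flow-invariant subset of $Z$ which meets each $V_j$ in a finite set. A path $\beta$ in $\wM\setminus Z_q$ therefore has an intersection number $\beta\cdot W^s(q)$. We adopt the convention that an endpoint lying on $W^s(q)$ is first pushed slightly to the positive side. This defines a singular $1$-cocycle on $\wM\setminus Z_q$.

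\begin{definition}\label{def.cocycle}
For a path $\beta$ in $\wM\setminus Z$, we set
$$\pair\beta=\sum_q\bigl(\beta\cdot W^s(q)\bigr)\,q\in N_1.$$
\end{definition}

\begin{remark}\label{rem.cocycle}
By Remark \ref{rem.compact}, this sum has finitely many terms at each level. Every $q$ which occurs satisfies $h(q)\geq\min_\beta h$ and $E(q)\leq\max_\beta E$. In particular, the sum does belong to $N_1$.

The construction is $G$-equivariant, is additive under concatenation, and vanishes on pieces of trajectories. Consequently, $\pair\beta$ does not change when $\beta$ is slid along the flow. If $p$ has index $2$ and level $j+\frac12$, then the circle $S_p=W^u(p)\cap V_{j+1}$ misses $Z$ by transversality. With its natural orientation, it satisfies $\pair{S_p}=\partial p$.
\end{remark}

\subsection{Residues}

A {\it patch} is a compact convex planar region, smoothly embedded in $V$, which maps injectively to $\Sigma$. Winding numbers in a patch are computed in its planar coordinate.

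\begin{proposition}\label{prop.residue}
Let $D\subseteq V_j$ be a patch and let $\beta$ be a closed path in $D\setminus P$. Then
$$\pair\beta=\sum_{x\in P\cap D}\pm\,w(\beta,x)\,\partial p(x).$$
For each $i$, at most two points $x\in P\cap D$ satisfy $h(p(x))=i$.
\end{proposition}

\begin{proof}
Fix $q$ of index $1$, and consider a sufficiently small circle about $x\in P\cap D$. The flow carries it to a loop which winds once around the center of an entry disc of $p(x)$. It then carries it to a loop in the exit cylinder, close to $S_{p(x)}$. A neighborhood of $S_{p(x)}$ misses $Z_q$, so our circle has intersection number $\pm n(p(x),q)$ with $W^s(q)$. The sign does not depend on $q$. In particular, $n(p(x),q)=0$ unless $x\in Z_q$.

Now enlarge $D$ slightly and remove the finite set $Z_q\cap V_j$. In the resulting surface, $\beta$ is homologous to the sum of the small circles about the removed points $x$, with multiplicities $w(\beta,x)$. This proves the formula, one coefficient at a time.

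For the last assertion, the critical points of level $i$ form one orbit of $\ker\chi$. Each has two stable separatrices, and each separatrix meets $V_j$ at most once. The points in question therefore lie over at most two points of $\Sigma$.
\end{proof}

\section{The Kneading Equation}

We now show that the Novikov differential solves a finite linear system whose coefficients grow polynomially.

\begin{definition}
Let $\Lambda_0\subseteq\Lambda$ be the ring of sums $\sum a_gg$ which have finitely many terms for each value of $\chi$ and are supported, for some $C$, in the region
$$\chi\geq-C,\qquad\xi+c\chi\leq C.$$
An element of $\Lambda_0$ is {\it tempered} if $\sum_{\chi(g)=k}|a_g|$ is bounded by a polynomial in $k$. The tempered elements form a subring containing $\ZZ[G]$.
\end{definition}

Choosing one critical point of index $1$ in each $G$-orbit, we identify the elements of $N_1$ with row vectors. By Remark \ref{rem.cocycle}, each $\pair\beta$ has entries in $\Lambda_0$.

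\begin{theorem}\label{thm.knead}
There is a finite matrix $X$ over $\Lambda_0$, whose rows include $\partial p$ for one point $p$ in each orbit of index $2$, which satisfies an equation
$$X=KX+B.$$
Here $K$ and $B$ have tempered entries, and $K$ is supported where $\chi>0$.
\end{theorem}

\subsection{Generators}

Fix a Riemannian metric on $\Sigma$. A family of paths in $V$ is {\it bounded} if, for some $C$, each member is a concatenation of at most $C$ smooth arcs of length and curvature at most $C$. The members of a bounded family which lie in a given patch have uniformly bounded winding about every point they miss. Indeed, each can be cut into boundedly many arcs which are graphs over lines. Such an arc misses a ray from the given point, so it has $|w|\leq1$.

We will often join two points of a convex region, neither of which lies in $P$, by a {\it two-segment path} which misses $P$. This is possible because the middle vertex need only avoid countably many lines.

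\begin{construction}\label{con.return}
Define $\varphi:V\setminus P\to(V\setminus P)\amalg\{\ast\}$ by following the trajectory of $z\in V_j$ to $V_{j+1}$. If it converges to a critical point of index $1$ on the way, continue along the positive unstable separatrix. If it converges to a sink on the way, put $\varphi z=\ast$. Transversality guarantees that $\varphi z\notin P$.

Choose a smooth triangulation of $\Sigma$ whose $1$-skeleton misses the image of $P$, and lift it to $V$. Take it so fine that each closed star lies in a patch. For each $z\in V\setminus P$, choose a closed triangle containing $z$, a vertex $b(z)$ of that triangle, and a two-segment path $\kappa_z$ from $b(z)$ to $z$ which lies in the triangle and misses $P$. Make these choices equivariantly. The paths $\kappa_z$ form a bounded family. Put
$$u(z)=\pair{\kappa_z},\qquad u(\ast)=0.$$
We call a point of $V$ {\it marked} if it is the image under $\varphi$ of a vertex, or the center of an exit disc of a critical point of index $1$.
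\end{construction}

\begin{definition}\label{def.gen}
A {\it generator} $x$, with {\it value} $[x]\in N_1$, is one of the following:
\begin{itemize}
\item[$(a)$] A critical point $q$ of index $1$, with value $q$.
\item[$(b)$] A critical point $p$ of index $2$, with value $\partial p$.
\item[$(c)$] An oriented edge $e$ of the triangulation, with value $\pair e$.
\item[$(d)$] A marked point $z$, with value $u(z)$.
\end{itemize}
We evaluate $h$ and $E$ on an edge at its initial vertex. The group $G$ acts freely on the generators with finitely many orbits, and $[gx]=g[x]$. The value $[x]$ involves only critical points of level at least $h(x)$.
\end{definition}

\begin{notation}\label{not.O}
Suppose we are given a family of pairs $(y,z)\in N_1\times V$. We write $y=O(z)$ if there are expansions $y=\sum_xa_x[x]$ with $a_x\in\ZZ$, and one constant $C$ for the whole family, such that:
\begin{itemize}
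\item We have $a_x=0$ unless $h(x)\geq h(z)$ and $E(x)\leq E(z)+C$.
\item We have $\sum_{h(x)=i}|a_x|\leq C$ for every $i$.
\end{itemize}
Such a sum is finite in each coefficient. We write $y=O^+(z)$ if, in addition, only generators with $h(x)>h(z)$ occur.

Both conditions are preserved by sums of boundedly many terms. Since $dE$ is $G$-invariant, they are also preserved by moving $z$ a bounded distance within $V$. If $z'\in V$ comes strictly after $z$ on a broken trajectory, then anything which is $O(z')$ is $O^+(z)$.
\end{notation}

\begin{remark}\label{rem.replace}
We use only finitely many orbits of patches: those containing the stars, the discs $D_\pm$, and rectangles covering the cylinders. For these, Proposition \ref{prop.residue} has the following consequence. Suppose that $\beta$ and $\beta'$ lie in one patch, miss $P$, and have the same endpoints $z$ and $z'$. If their winding numbers are uniformly bounded, then
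$$\pair\beta=\pair{\beta'}+O^+(z).$$
\end{remark}

\subsection{Straightening and Transport}

\begin{lemma}[Straightening]\label{lem.straight}
Let $\beta$ range over a bounded family of paths in $V\setminus P$, and let $z$ and $z'$ be its initial and final points. Then
$$\pair\beta=u(z')-u(z)+O(z).$$
\end{lemma}

\begin{proof}
Cutting $\beta$ into boundedly many pieces, we may assume that it lies in the open star of a vertex. Then $\kappa_z$ and $\kappa_{z'}$ lie in the closed star, and $b(z)$ is joined to $b(z')$ by at most two edges of that star. Apply Remark \ref{rem.replace} to this edge path and to the concatenation $\kappa_z\beta\kappa_{z'}^{-1}$.
\end{proof}

The next statement trades the generators at the level of $z$ for generators at strictly greater levels. This is where Theorem \ref{thm.twist} enters.

\begin{proposition}[Transport]\label{prop.transport}
In the situation of Lemma \ref{lem.straight}, we have
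$$\pair\beta=u(\varphi z')-u(\varphi z)+O^+(z).$$
\end{proposition}

\begin{proof}
Cutting $\beta$ into boundedly many pieces, we reduce to four cases.

$(1)$ {\it The path lies in a fixed closed $G$-invariant set on which all trajectories reach the next level unbroken.} This set has compact quotient, and $\varphi$ is the restriction of a local diffeomorphism defined near it. The paths $\varphi\beta$ therefore form a bounded family. Since $\pair\beta=\pair{\varphi\beta}$, we conclude by applying Lemma \ref{lem.straight} to $\varphi\beta$.

$(2)$ {\it The path lies in a sphere component of $V$ which flows directly to a sink.} Then $\pair\beta=0$ and $\varphi z=\varphi z'=\ast$.

$(3)$ {\it The path lies in an entry disc of a critical point of index $2$.} The center of the disc belongs to $P$, so $\varphi z$ and $\varphi z'$ lie in the same half of the exit cylinder, away from $r=0$. Join them there by a two-segment path $\alpha$ which misses $P$. Then $\Psi\alpha$ joins $z$ to $z'$, misses $P$, and has bounded winding by Theorem \ref{thm.twist}. Remark \ref{rem.replace} gives
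$$\pair\beta=\pair{\Psi\alpha}+O^+(z)=\pair\alpha+O^+(z).$$
The paths $\alpha$ form a bounded family, and we apply Lemma \ref{lem.straight} to them.

$(4)$ {\it The path lies in a rectangle $I\times[-1,1]$ of the entry cylinder of a critical point $q$ of index $1$.} Choose a point $o$ of the rectangle on the circle $r=0$. This circle lies in $W^s(q)$, so it misses $P$. Join $o$ to $z$ by a two-segment path $\alpha$ which misses $P$, and which either lies in the circle or meets it only at $o$. Choose $\alpha'$ similarly for $z'$. By Remark \ref{rem.replace}, we have $\pair\beta=\pair{\alpha'}-\pair\alpha+O^+(z)$. It is therefore enough to show that
$$\pair\alpha=u(\varphi z)+O^+(z).$$

If $\alpha$ lies in the circle, then $\pair\alpha=0$ and $\varphi z$ is marked, so this holds. Otherwise, $\Psi\alpha$ is a path missing $P$ from the center $o'$ of an exit disc to $\varphi z$. For $q'\neq q$ of index $1$, neither $o$ nor $o'$ belongs to $\overline{W^s(q')}$, by transversality. Short initial pieces of $\alpha$ and $\Psi\alpha$ thus miss $W^s(q')$, while the remaining pieces are related by the flow. Moreover, $\alpha$ meets $W^s(q)$ only at $o$, and $\Psi\alpha$ does not meet it at all. Hence
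$$\pair\alpha-\pair{\Psi\alpha}\in\{0,\pm q\}.$$
By Theorem \ref{thm.twist} and Remark \ref{rem.replace}, we can replace $\Psi\alpha$ by a two-segment path in the exit disc, with error $O^+(z)$. Lemma \ref{lem.straight} now gives $\pair\alpha=u(\varphi z)-u(o')+O^+(z)$. This suffices, because $o'$ is marked.
\end{proof}

\subsection{The Proof of Theorem \ref{thm.knead}}

Apply Proposition \ref{prop.transport} to the paths $\kappa_z$. Since $\varphi b(z)$ is marked or equal to $\ast$, we obtain
$$u(z)=u(\varphi z)+O^+(z),$$
with one constant for all $z\in V\setminus P$. We iterate this identity, stopping if we reach $\ast$. The element $u(\varphi^kz)$ involves only levels greater than $h(z)+k$, and $E(\varphi^kz)\leq E(z)$. In the limit we find
\begin{equation}\label{eq.u}
u(z)=\sum_xa_x[x],\qquad\sum_{h(x)=i}|a_x|\leq C(1+i-h(z))\quad\text{for }i>h(z),
\end{equation}
where only generators with $h(x)>h(z)$ and $E(x)\leq E(z)+C$ occur.

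Every generator of type $(b)$, $(c)$ or $(d)$ has an expansion of this kind in generators of strictly greater level. For marked points, this is \eqref{eq.u}. For edges, it follows from Proposition \ref{prop.transport}, since the images of the endpoints are marked or equal to $\ast$. For a critical point $p$ of index $2$, apply Lemma \ref{lem.straight} to the closed path $S_p$, which lies at level $h(p)+\frac12$.

Choose representatives $x_1,\ldots,x_n$ for the orbits of generators of these three types, with levels in $[0,m)$. Let $X$ have rows $[x_1],\ldots,[x_n]$. The expansions read $X=KX+B$, where $B$ collects the generators of type $(a)$. Both $K$ and $B$ are tempered.

If $gx_l$ occurs in the expansion of $x_k$, then $\chi(g)+h(x_l)>h(x_k)$. Since $\chi(g)\in m\ZZ$, this forces $\chi(g)\geq0$. If $\chi(g)=0$, it forces $h(x_l)>h(x_k)$. The part $K_0$ of $K$ supported on $\ker\chi$ is therefore a nilpotent matrix over $\ZZ[G]$. We finish by replacing $K$ and $B$ with $(1-K_0)^{-1}(K-K_0)$ and $(1-K_0)^{-1}B$. \qed

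\subsection{Convergence and Continuation}

\begin{notation}
For $a=\sum a_gg\in\Lambda$, put
$$\|a\|_\sigma=\sum|a_g|e^{\sigma\xi(g)},\qquad a(s)=\sum a_g\rho(g)e^{s\xi(g)}.$$
Let $\cO$ be the set of those $a$ such that $\|a\|_\sigma<\infty$ for large $\sigma$, and such that $a(s)$ extends meromorphically to $\re s>0$ for every $\rho$. This is a subring of $\Lambda$. It contains the tempered elements, for which $\|a\|_\sigma$ is finite whenever $\sigma>0$.
\end{notation}

\begin{proposition}\label{prop.O}
The entries of $X$ belong to $\cO$. So do the entries of $\pair\beta$, for every smooth immersed path $\beta$ in $V\setminus P$.
\end{proposition}

\begin{proof}
Give $a\in\Lambda_0$ the norm $\sum|a_g|\tau^{\chi(g)}$, where $0<\tau<1$, and give a matrix the sum of the norms of its entries. Then $B$ has finite norm, and the norm of $K$ tends to zero with $\tau$. Since $K$ raises $\chi$, we have $X=\sum_{k\geq0}K^kB$ coefficientwise. Hence $X$ has finite norm for small $\tau$. On the support of $X$ we have $\xi\leq C-c\chi$, so $\|X\|_\sigma<\infty$ for large $\sigma$.

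It follows that $(1-K(s))X(s)=B(s)$ for large $\re s$, where $K(s)$ and $B(s)$ are holomorphic on $\re s>0$. We claim that $\det(1-K(s))$ is not identically zero. It is the sum of $1$ and of multiples of exponentials $e^{s\xi(g)}$ with $\chi(g)>0$. Each such $g$ has $\xi(g)\neq0$, by Lemma \ref{lem.h}$(a)$. The determinant is thus an absolutely convergent Dirichlet series with a nonzero coefficient, and with finitely many exponents above any bound. Its leading term dominates as $s\to+\infty$, which proves the claim. Cramer's rule now continues $X(s)$.

By Lemma \ref{lem.straight} and \eqref{eq.u}, the vector $\pair\beta$ is a tempered vector plus a tempered combination of the rows of $X$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.A} and \ref{thm.B}]
The differentials $N_1\to N_0$ and $N_3\to N_2$ have entries in $\ZZ[G]$, because they count one-dimensional separatrices, and $M$ contains only finitely many of these. Together with Proposition \ref{prop.O}, this shows that every entry $a$ of $\partial$ lies in $\cO$. This is Theorem \ref{thm.B}$(1)$. Theorem \ref{thm.A} follows from the inequality $\sum_{\xi(g)\geq-R}|a_g|\leq e^{\sigma R}\|a\|_\sigma$.

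For Theorem \ref{thm.B}$(2)$, take $\rho$ trivial and $t=e^{-s}$ to obtain the continuation to the unit disc. We now use a theorem of P\'olya \cite{polya}: a power series with integer coefficients is rational if it extends, with finitely many poles, to a simply connected domain of conformal radius greater than $1$ about the origin. Suppose that an incidence series extends meromorphically across a point of the unit circle. Then it is meromorphic on a simply connected domain strictly containing the unit disc. A slightly smaller, relatively compact domain still has conformal radius greater than $1$ and contains finitely many poles. P\'olya's theorem applies after multiplication by a power of $t$, so the series is rational. An example which is not rational is given in Proposition \ref{prop.example}.
\end{proof}

\subsection{Example: A Natural Boundary}

\begin{proposition}\label{prop.example}
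Let $S$ be a closed orientable surface of genus two. There is a circle-valued Morse function on $S\times S^1$, with a transverse gradient, having an incidence series which is not rational.
\end{proposition}

\begin{proof}
Choose a flat torus with a linear map to $\RR/\ZZ$ which has connected fibers and dense gradient lines. Realize $S$ as a double cover branched over two points on different gradient lines. The map pulls back to a Morse function $f_\pi$ on $S$ whose only critical points are two saddles. Let $v_\pi$ be its negative gradient for a conformal metric. There are no saddle connections, and the stable manifold of a saddle $q$ is the full preimage of a dense ray.

In the infinite cyclic cover, the lifts of $W^s(q)$ are properly embedded. Their intersection numbers with a path $\beta$ form a series $I(\beta)\in\ZZ((t))$, which is invariant under homotopies fixing the endpoints. If $\beta$ is a short straight segment transverse to the flow, then $I(\beta)\neq0$: some lift crosses it, by density, and no lift crosses it twice.

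Choose a second Morse function $f_0$, homotopic to $f_\pi$, with a transverse gradient $v_0$. Arrange that some saddle $p$ has unstable separatrices ending at two different sinks $x$ and $x'$; this requires only a modification in a disc. Extend these data to functions $f_\theta$ and vector fields $v_\theta$, for $\theta\in\RR/2\pi\ZZ$, which are independent of $\theta$ near $0$ and near $\pi$. Put
$$f=f_\theta+L\cos\theta,\qquad v=v_\theta+\sin\theta\,\partial_\theta.$$
For large $L$, we have $df(v)<0$ away from the zeros of $v$. Near the zeros, $v=-\grad f$ for a product metric. Hence $v=-\grad f$ for some metric on $S\times S^1$.

The flow over the two halves of the circle gives diffeomorphisms $k_\pm$ from a fiber near $\theta=0$ to a fiber near $\theta=\pi$. By varying $v_\theta$, we can make these any diffeomorphisms isotopic to the identity. The field $v$ is transverse exactly when $k_\pm$ carry the unstable manifolds of $v_0$ transversally to the stable manifolds of $v_\pi$. Fix such a choice. The incidence series from $(p,0)$ to $(q,\pi)$ is $\pm I(k_+\beta_p)\pm I(k_-\beta_p)$, where $\beta_p$ is the closure of a lift of $W^u(p)$.

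Now compose $k_+$ with the map $z\mapsto z+\eta(z)y$, for small $y\in\RR^2$. Here $\eta\geq0$ is a bump function equal to $1$ at $k_+(x)$, supported in a small flat disc which misses $k_+(x')$. By Sard's theorem, transversality holds for almost every $y$. The series attached to two such parameters $y$ and $y'$ differ by $\pm I(\beta)$, where $\beta$ lifts the segment from $k_+(x)+y$ to $k_+(x)+y'$. They are therefore distinct unless $y-y'$ is parallel to the flow. We obtain uncountably many series, and only countably many elements of $\ZZ((t))$ are rational.
\end{proof}

\section{Closed Orbits}\label{sec.orbits}

It remains to prove Theorem \ref{thm.C}. We will deduce it from Proposition \ref{prop.O} and the known relation between closed orbits and torsion.

\subsection{The Comparison Map}

Choose a smooth triangulation of $M$ which is transverse to all stable manifolds, whose $2$-skeleton misses the zeros of $v$, and whose edges are nowhere tangent to $v$. Any smooth triangulation acquires these properties after a generic diffeomorphism. Define
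$$\Phi:\Lambda\otimes_{\ZZ[G]}C_\ast(\wM)\to N_\ast,\qquad\Phi(\Delta)=\sum_x\bigl(\Delta\cdot W^s(x)\bigr)\,x,$$
where $x$ ranges over the critical points whose index is the dimension of the simplex $\Delta$. We use the following result of Sch\"utz, which extends work of Hutchings--Lee \cite{hl} and Pajitnov \cite{paj4}.

\begin{theorem}[Sch\"utz \cite{schutz1,schutz2}]\label{thm.schutz}
For a transverse gradient, $\Phi$ is a chain homotopy equivalence. Its torsion in $K_1(\Lambda)/\pm G$ is represented by a unit $1-a$, where $a$ is supported in $\xi<0$. If the closed orbits are nondegenerate, then the image of $\log(1-a)$ among formal sums of conjugacy classes is $\pm\sum_\gamma\nu(\gamma)\gamma$. The overall sign depends only on conventions.
\end{theorem}

\begin{lemma}\label{lem.Phi}
The entries of $\Phi$ belong to $\cO$.
\end{lemma}

\begin{proof}
If $\omega$ has no zeros, then $\Phi=0$. Otherwise, the preceding sections apply. In degrees $0$ and $3$, the sum defining $\Phi(\Delta)$ is finite.

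In degree $1$, we have $\Phi(\Delta)=\pair\Delta$. Every noncritical point reaches $V$ in finite positive or negative time. We can therefore cut $\Delta$ into finitely many pieces and slide each into $V\setminus P$. The resulting paths are immersed, since $\Delta$ is nowhere tangent to $v$. Now apply Proposition \ref{prop.O}.

In degree $2$, we show that the entries are tempered. We first claim that sufficiently short pieces of stable separatrices have bounded intersection number with the triangle $\Delta$. Near a point of $\Delta$, choose coordinates in which $\Delta$ is a flat triangle in a plane. If $v$ is transverse to the plane at this point, a short piece meets it at most once. If $v$ is tangent to the plane, then within the plane it is transverse to the edges through the point. The projection of a short piece to the plane thus crosses each of these edges at most once. Each subarc lying over $\Delta$ contributes at most $1$ in absolute value. The claim follows by compactness of $\Delta$.

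Let $p$ have index $2$ and level $i$. Then
$$\sum_{h(p')=i}|\Delta\cdot W^s(p')|=\sum_{g\in\ker\chi}|g\Delta\cdot W^s(p)|.$$
On the union of these triangles $g\Delta$, the function $h$ is bounded, and near that union $dh(v)$ has a positive lower bound. The visits of $W^s(p)$ to the union are therefore covered by boundedly many short pieces, each meeting boundedly many triangles. So the sum is bounded independently of $i$. Finally, every $p$ which occurs in $\Phi(\Delta)$ has $h(p)\geq\min_\Delta h$ and $E(p)\leq\max_\Delta E$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm.C}}

Let $d$ be the differential of the mapping cone of $\Phi$. Its entries lie in $\cO$, by Theorems \ref{thm.A} and \ref{thm.B} and Lemma \ref{lem.Phi}. By Theorem \ref{thm.schutz}, the cone has a contraction over $\Lambda$. Discarding the terms of sufficiently negative $\xi$, we obtain a matrix $\delta_0$ over $\ZZ[G]$ such that
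$$d\delta_0+\delta_0d=1-H,$$
with $H$ supported in $\xi\leq-1$. The entries of $H$ lie in $\cO$, and $\|H\|_\sigma\to0$ as $\sigma\to\infty$. The geometric series and Cramer's rule show that $(1-H)^{-1}$ has entries in $\cO$. Since $H$ commutes with $d$, the matrix $\delta=\delta_0(1-H)^{-1}$ is a contraction defined over $\cO$.

The torsion of $\Phi$ is represented by the map $U=d+\delta$ from odd degrees to even degrees. Both $U$ and $U^{-1}$ have entries in $\cO$, because $(d+\delta)^2=1+\delta^2$ is unipotent.

Extend coefficients to $\RR$, and let $\mathcal D$ be the derivation $g\mapsto\xi(g)g$. For an invertible matrix $W$ over $\Lambda$, let $\ell(W)$ be the image of $\tr(W^{-1}\mathcal DW)$ among formal sums of conjugacy classes. The Leibniz rule and the trace property give $\ell(WW')=\ell(W)+\ell(W')$, so $\ell$ factors through $K_1(\Lambda)$. We have $\ell(\pm g)=\xi(g)\cdot1$, and $\ell(1-a)$ is the image of $\mathcal D\log(1-a)$. Theorem \ref{thm.schutz} therefore gives
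\begin{equation}\label{eq.trace}
\ell(U)=\lambda\cdot1\pm\sum_\gamma\xi(\gamma)\nu(\gamma)\gamma
\end{equation}
for some $\lambda\in\RR$.

The left side has finite norm $\|\cdot\|_\sigma$ for large $\sigma$. All but finitely many classes with $\nu(\gamma)\neq0$ satisfy $\xi(\gamma)\leq-1$. It follows that $\sum|\nu(\gamma)|e^{\sigma\xi(\gamma)}<\infty$, which is the exponential bound.

Finally, apply $\gamma\mapsto\tr\rho(\gamma)e^{s\xi(\gamma)}$ to \eqref{eq.trace}. For large $\re s$, we obtain
$$\frac d{ds}\log\det U(s)=\lambda\pm\frac d{ds}\log\zeta_\rho(s).$$
Thus $\zeta_\rho(s)^{\pm1}$ is a nonzero constant multiple of $e^{-\lambda s}\det U(s)$, which is meromorphic on $\re s>0$ and not identically zero. \qed

\begin{thebibliography}{99}

\bibitem{arnold} V. I. Arnold, {\it Dynamics of intersections}, in Analysis, et cetera, Academic Press, 1990, 77--84.

\bibitem{baillif} M. Baillif, {\it Kneading operators, sharp determinants, and weighted Lefschetz zeta functions in higher dimensions}, Duke Math. J. 124 (2004), 145--175.

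\bibitem{bh1} D. Burghelea and S. Haller, {\it Dynamics, Laplace transform and spectral geometry}, J. Topol. 1 (2008), 115--151.

\bibitem{bh2} D. Burghelea and S. Haller, {\it Torsion, as a function on the space of representations}, arXiv:math/0507587.

\bibitem{gg} J.-M. Gambaudo and \'E. Ghys, {\it Enlacements asymptotiques}, Topology 36 (1997), 1355--1379.

\bibitem{hl} M. Hutchings and Y.-J. Lee, {\it Circle-valued Morse theory, Reidemeister torsion, and Seiberg--Witten invariants of $3$-manifolds}, Topology 38 (1999), 861--888.

\bibitem{lt} J. Lurie and H. L. Tanaka, {\it Associative algebras and broken lines}, arXiv:1805.09587.

\bibitem{mt} J. Milnor and W. Thurston, {\it On iterated maps of the interval}, in Lecture Notes in Mathematics 1342, Springer, 1988, 465--563.

\bibitem{novikov} S. P. Novikov, {\it Quasiperiodic structures in topology}, in Topological Methods in Modern Mathematics, Publish or Perish, 1993, 223--233.

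\bibitem{paj1} A. Pajitnov, {\it The incidence coefficients in the Novikov complex are generically rational functions}, arXiv:dg-ga/9603006.

\bibitem{paj2} A. Pajitnov, {\it Incidence coefficients in the Novikov complex for Morse forms: rationality and exponential growth properties}, arXiv:dg-ga/9604004.

\bibitem{paj3} A. Pajitnov, {\it $C^0$-generic properties of boundary operators in Novikov complex}, arXiv:math/9812157.

\bibitem{paj4} A. Pajitnov, {\it Closed orbits of gradient flows and logarithms of non-abelian Witt vectors}, K-Theory 21 (2000), 301--324.

\bibitem{polya} G. P\'olya, {\it \"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe}, Math. Ann. 99 (1928), 687--706.

\bibitem{schutz1} D. Sch\"utz, {\it Gradient flows of closed $1$-forms and their closed orbits}, Forum Math. 14 (2002), 509--537.

\bibitem{schutz2} D. Sch\"utz, {\it One-parameter fixed-point theory and gradient flows of closed $1$-forms}, K-Theory 25 (2002), 59--97.

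\bibitem{shilnikov} L. P. Shilnikov, {\it On a Poincar\'e--Birkhoff problem}, Mat. Sb. 74 (1967), 378--397.

\end{thebibliography}
\end{document}
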